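\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,bm}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\veps}{\varepsilon}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coef}{coef}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{notations}[theorem]{Notations/Remarks}
\newtheorem{recipe}[theorem]{Recipe}

\begin{document}

\title[A single axiom for every finitely generated field]
{A short proof that every finitely generated field\\
is characterized by a single axiom}
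\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pop and Dittmann proved that a finitely generated field of characteristic
$\neq2$ is determined, among finitely generated fields, by one first-order
sentence. We give a short proof. It starts from the same results of Rumely and
Poonen, but uses the inverse function theorem over a local field and the norm
principle for quaternion algebras in place of higher dimensional local-global
principles and alterations. The argument works in all characteristics, so it
also removes the hypothesis of resolution of singularities in characteristic two.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, formulas and sentences are first-order in the language of rings, and
$\mathfrak{Th}(K)$ is the set of sentences true in a field $K$. In general
$\mathfrak{Th}(K)$ says little about $K$: for algebraically closed fields it
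records only the characteristic. The \defi{Elementary Equivalence versus
Isomorphism Problem} (EEIP) asks whether it determines $K$ in the class of
fields which are finitely generated over their prime field. The \defi{strong
EEIP} asks whether one sentence is enough.

\textsc{Rumely} [Ru], extending work of \textsc{Julia Robinson} [RoJ], solved
the strong EEIP in the class of global fields. For finitely generated fields,
\textsc{Pop} [P1] expressed the Kronecker dimension by a sentence, and
\textsc{Poonen} [Po] defined algebraic dependence. \textsc{Scanlon} [Sc] reduced
the strong EEIP to the definability of divisorial valuations. That definability
was proved by \textsc{Pop} [P2] in dimension two, and by \textsc{Pop} [P3] and
\textsc{Dittmann} [Di] in all dimensions in characteristic $\neq2$. The final
form of this proof is \textsc{Dittmann--Pop} [D-P], which also treats
characteristic two, assuming resolution of singularities in dimension $>3$. It
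rests on the cases of Kato's cohomological local-global principles proved by
\textsc{Jannsen} [Ja] and \textsc{Kerz--Saito} [K-S], and on Gabber's
alterations. In this note we prove the theorem without these tools, and with no
condition on the characteristic.

\begin{maintheo}
Let $K$ be a finitely generated field. There is a sentence $\vartheta_K$ whose
finitely generated models, among fields, are precisely the fields isomorphic
to~$K$.
\end{maintheo}

For $\chr(K)\neq2$ this is the Main Theorem of [P3]. In characteristic two and
dimension $>3$ the unconditional statement appears to be new. We deduce it in
Section~5 from the following result, whose precise form is
Theorem~\ref{precise}.

\begin{theorem}\label{biint}
Every infinite finitely generated field is bi-interpretable, with parameters,
with $(\N,+,\cdot)$.
\end{theorem}

The only definability results for fields which we import are the following.

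\begin{fact}[{[RoJ], [Ru], [Po]}]\label{input}
There are formulas, independent of the finitely generated field $L$, which do
the following in $L$:
\begin{itemize}
\item[\rm1)] express that $\chr(L)=0$, and in that case define the subset
$\N\subset L$;
\item[\rm2)] express that $t\in L$ is transcendental over the prime field, and
for such $t$ and $\chr(L)=p>0$, define $\F_p[t]\subset L$ with the parameter~$t$.
\end{itemize}
\end{fact}

Assertion 1) is [Po], Theorems 1.1 and 1.2, combined with the definition of $\N$
in $\Q$ from [RoJ]. For 2), Theorem 1.4 of [Po] defines transcendence and the
relative algebraic closure of $\F_p(t)$ in $L$. The latter is a global field, in
which [Ru], p.~211, defines $\F_p[t]$ uniformly; this consequence is recorded in
[Po], Section~5. The proofs in [P3] and [D-P] use [Ru] and [Po] as well. The deep
results behind these two papers, namely class field theory and the Milnor
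Conjecture, enter our proof only through Fact~\ref{input}.

Here is the idea. Fact~\ref{input} lets us number the elements of $\Q$ or
$\F_p(t_0)$ definably inside $K$, and we extend the numbering from a subfield
$k$ to $k(t)$, one variable at a time. For this we do not need to define a
valuation. It suffices to have one formula which \emph{separates} a given monic
polynomial $y\in k[t]$ from any given $z\neq y$ in $K$, using parameters from $k$
which may depend on both $y$ and $z$. Our formula says that a constant is a
reduced norm from a certain quaternion algebra. We have to solve this norm
equation only for $y$, and we may choose the constant last. The norm principle
then provides a solution, so no local-global principle is needed. This is Key
Lemma~\ref{key}.

We close the Introduction with two remarks.

First, several ingredients have precedents. Quadratic forms which are made
isotropic over a rational subfield by a $p$-adic choice of constants, and are
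shown to be anisotropic at a place of the larger field, occur in work on
Hilbert's Tenth Problem by \textsc{Kim--Roush} [K-R], \textsc{Moret-Bailly} [MB]
and \textsc{Eisentr\"ager} [Ei], following \textsc{Denef} [De] in the real case.
Obtaining a bi-interpretation by recognizing elements through their values is
the method of [Sc] and [AKNS]; compare also [DFI], Lemma 4.3 and
Proposition~4.4, for algebras. The characteristic-free presentation of norm
forms is as in [BDD], the lemmas of Section~2 are classical, and Section~5 is the
standard argument from [Sc]. What is new is Section~3.

Second, [P3] and [D-P] also show that geometric prime divisors are definable
\emph{uniformly} in all fields of a given dimension. That is the step which our
proof bypasses, and we do not reprove it.

\section{Norm forms and local fields}

\noindent A) \emph{Notations and a parity lemma}
\smallskip

Discrete valuations have value group $\Z$, and take the value $\infty$ at $0$.
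For an element $a$ of a field $F$ we set
\[
q_a(x_1,x_2):=x_1^2-x_1x_2-ax_2^2 .
\]
This is the norm form of $F[X]/(X^2-X-a)$, which is a separable $F$-algebra if
and only if $1+4a\neq0$. If $X^2-X-a$ has no root in $F$, then $1+4a\neq0$, for
otherwise $\chr(F)\neq2$ and $1/2$ is a root.

\begin{lemma}\label{parity}
Let $v$ be a discrete valuation of $F$ with $v(a)\geq0$, such that $X^2-X-a$ has
no root in the residue field. Then for all $x_1,x_2\in F$ one has
\[
v\big(q_a(x_1,x_2)\big)=2\min\{v(x_1),v(x_2)\}.
\]
\end{lemma}

\begin{proof}
If $(x_1,x_2)\neq(0,0)$, scale so that the minimum is $0$. The reduction of
$q_a$ has no non-trivial zero, so $q_a(x_1,x_2)$ is a unit.
\end{proof}

\noindent B) \emph{The norm principle}
\smallskip

Norms from a splitting field of a central simple algebra are reduced norms, see
[G-S], Section~2.6. We recall the proof in the case we need, which is also a
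case of Knebusch's norm principle.

\begin{lemma}\label{norm}
Let $a,w\in F$ satisfy $(1+4a)w\neq0$, and let $F'|F$ be a finite extension over
which $q_a$ represents $w$. Then for every $e\in F'^\times$ there are
$x_1,\dots,x_4\in F$ with
\[
q_a(x_1,x_2)-w\,q_a(x_3,x_4)=N_{F'|F}(e).
\]
\end{lemma}

\begin{proof}
The left hand side is the reduced norm of $(x_1-x_2\xi)+(x_3-x_4\xi)\eta$ in the
quaternion $F$-algebra $A$ given by $\xi^2=\xi+a$, $\eta^2=w$,
$\eta\xi=(1-\xi)\eta$. If $A$ is split, its reduced norm is surjective. So let
$A$ be a division algebra.

The reduced norm has a non-trivial zero over $F'$, hence
$A\otimes_FF'\cong M_2(F')$. Thus $V:=F'\oplus F'$ is an $A$-vector space, of
dimension $m=[F':F]/2$, and $F'$ embeds into $\End_A(V)\cong M_m(A)$. This
central simple algebra has degree $2m=[F':F]$, so its reduced norm restricts to
$N_{F'|F}$ on $F'$. By Gaussian elimination, an invertible matrix over $A$ is a
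product of unipotent elementary matrices and a diagonal matrix. Its reduced
norm is therefore that of an element of~$A$.
\end{proof}

\noindent C) \emph{Embeddings into local fields}
\smallskip

The following is a form of the embedding theorem of Lech and \textsc{Cassels}
[Ca].

\begin{lemma}\label{embed}
Let $k_0$ be a global field, and $l$ be a finite separable extension of a
rational function field $k_0(\bm s)$, $\bm s=(s_1,\dots,s_m)$, $m\geq0$. Then
$l$ embeds over $k_0$ into the completion $\Omega$ of $k_0$ at some
non-archimedean place.
\end{lemma}

\begin{proof}
Write $l=k_0(\bm s)[U]/(G)$ with $G\in k_0[\bm s,U]$ monic and separable in $U$.
Choose $\bm\sigma\in k_0^m$ such that $G(\bm\sigma,U)$ is separable. Infinitely
many places of $k_0$ split completely in the splitting field of this
polynomial, so it has a simple root in some non-archimedean completion $\Omega$.
By Hensel's Lemma, $G(\bm\sigma',U)$ has a root in $\Omega$ for all
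$\bm\sigma'\in\Omega^m$ near $\bm\sigma$. Since $k_0$ is countable and balls in
$\Omega$ are uncountable, we can take the coordinates of $\bm\sigma'$
algebraically independent over $k_0$. Send $\bm s$ to $\bm\sigma'$ and $U$ to
the root.
\end{proof}

\section{Consequences of the norm principle}

\noindent A) \emph{Perturbing a norm}

\begin{proposition}\label{perturb}
Let $(\Omega,v)$ be a non-archimedean local field and $k\subset\Omega$ be a
dense subfield. Let $a\in k$ with $1+4a\neq0$, let $f\in k[T]$ be monic of degree
$n\geq1$, and let $h\in k[T]$ have degree $<2n$. Then there are
$\veps,b\in k^\times$ with $v(b)=1$ such that, for $w:=q_a(f,1)+\veps h$, the
equation
\[
q_a(x_1,x_2)-w\,q_a(x_3,x_4)=b
\]
has a solution in $k(T)$.
\end{proposition}

\begin{proof}
\underline{Step 1}. \emph{Choice of $\veps$.} Let $P_m$ be the affine space over
$k$ of polynomials in $T$ of degree $<m$. Consider the polynomial map
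\[
\Psi:P_n\times P_n\to P_{2n},\qquad
(g_1,g_2)\mapsto q_a(f+g_1,\,1+g_2)-q_a(f,1).
\]
One has $\Psi(0)=0$, and the differential of $\Psi$ at $0$ is
\[
(g_1,g_2)\mapsto(2f-1)g_1-(f+2a)g_2=(f+2a)(2g_1-g_2)-(1+4a)g_1 .
\]
This is bijective, by division with remainder by $f+2a$. By the inverse function
theorem over $\Omega$ (Hensel's Lemma in several variables), for
$\veps\in k^\times$ small enough there is an $\Omega$-point $g=(g_1,g_2)$ with
$\Psi(g)=\veps h$ at which the differential of $\Psi$ is still bijective. By the
Jacobian criterion, the $k$-scheme $\Psi^{-1}(\veps h)$ is \'etale at $g$. Hence
the coefficients of $g_1,g_2$ generate a finite separable extension $E|k$ inside
$\Omega$, and
\[
w=q_a(f+g_1,\,1+g_2)\quad\text{in }E[T].
\]

\underline{Step 2}. \emph{Choice of $b$.} Since $E|k$ is separable and
$E\subset\Omega$, one has $E\otimes_k\Omega\cong\Omega\times B$ for some
(possibly zero) $\Omega$-algebra $B$. If $\pi$ is a uniformizer of $\Omega$, the
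element $(\pi,1)$ has norm $\pi$ over $\Omega$. Now $E$ is dense in
$E\otimes_k\Omega$, because $k$ is dense in $\Omega$. For $e\in E$ close to
$(\pi,1)$, the element $b:=N_{E|k}(e)$ thus has $v(b)=1$.

Finally $w\neq0$, being monic of degree $2n$, and $b=N_{E(T)|k(T)}(e)$. Apply
Lemma~\ref{norm} to the extension $E(T)|k(T)$.
\end{proof}

\noindent B) \emph{A criterion for equality with a given polynomial}

\begin{notations}\label{setup}
Let $K$ be an infinite finitely generated field.
\begin{itemize}
\item[1)] Prime fields are perfect, so $K$ has a separating transcendence basis
over its prime field. Thus there are a subfield $k_0=\Q$ or $k_0=\F_p(t_0)$, with
$t_0$ transcendental, and $t_1,\dots,t_d\in K$ algebraically independent over
$k_0$, $d\geq0$, such that $K$ is finite separable over $k_0(t_1,\dots,t_d)$.
\item[2)] We set $k_i:=k_0(t_1,\dots,t_i)$. For $1\leq i\leq d$ we let
$S_i\subset k_{i-1}[t_i]$ be the set of monic non-constant polynomials in $t_i$.
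\item[3)] For $\bm c=(\alpha,\beta,\veps,a,b)$, let $\varphi(z;t,\bm c)$ be the
formula saying that $t\neq\alpha$ and that there are $x_1,\dots,x_4$ with
\[
q_a(x_1,x_2)-\Big(z^2-z-a+\veps\,\frac{z-\beta}{t-\alpha}\Big)\,q_a(x_3,x_4)=b .
\tag{$*$}
\]
\end{itemize}
\end{notations}

\begin{keylemma}\label{key}
Let $1\leq i\leq d$, and set $k:=k_{i-1}$, $t:=t_i$. For $y\in S_i$ and $z\in K$
the following are equivalent:
\begin{itemize}
\item[\rm i)] $z=y$.
\item[\rm ii)] For all $\bm c\in k^5$: if $\varphi(y;t,\bm c)$ holds in $K$, then
so does $\varphi(z;t,\bm c)$.
\end{itemize}
\end{keylemma}

\begin{proof}
Only ii) $\Rightarrow$ i) needs proof. Write $y=f(t)$ with $f\in k[T]$, and
suppose that $z\neq y$. We construct $\bm c$ violating ii).

\smallskip
\underline{Step 1}. \emph{A place at which $y$ and $z$ differ.} Let
$k':=k_0(t_j\mid j\neq i)$, so that $k\subset k'$ and $K|k'(t)$ is finite
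separable. For all but finitely many $\alpha\in k_0$, the places of $K|k'$ above
$t=\alpha$ are unramified, have residue field separable over $k'$, and are
neither zeros nor poles of $z-y$. Fix such an $\alpha$ and such a place, with
valuation $\ord$ and residue field $l$. Set $\beta:=f(\alpha)\in k$. Since
$\ord(y-\beta)>0$, we have
\[
\ord(t-\alpha)=1,\qquad \ord(z-\beta)=0 .
\]

\underline{Step 2}. \emph{The formula holds for $y$.} By Lemma~\ref{embed} we may
view $k_0\subset k\subset l\subset\Omega$, where $(\Omega,v)$ is a
non-archimedean completion of $k_0$. In particular $k$ is dense in $\Omega$. On
the finite residue field of $\Omega$, the map $x\mapsto x^2-x$ is not injective,
hence not surjective. So there is $a\in k_0$ with $v(a)\geq0$ such that
$X^2-X-a$ has no root in that residue field. It then has no root in $\Omega$,
hence none in $l$, and $1+4a\neq0$.

Apply Proposition~\ref{perturb} to $a$, $f$ and the polynomial
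$h:=(f-\beta)/(T-\alpha)$. We obtain $\veps,b\in k^\times$ with $v(b)=1$ such
that $\varphi(y;t,\bm c)$ holds for $\bm c:=(\alpha,\beta,\veps,a,b)$, with
witnesses in $k(t)\subset K$.

\smallskip
\underline{Step 3}. \emph{The formula fails for $z$.} Suppose that
$x_1,\dots,x_4\in K$ satisfy $(*)$. By Step~1, the expression in parentheses has
order $-1$. By Lemma~\ref{parity} for $\ord$, the first term on the left of $(*)$
is zero or has even order, and the second is zero or has odd order. Since
$\ord(b)=0$, the first term has order $0$ and the second has order $>0$. By the
same lemma $x_1,x_2$ are integral, and reducing $(*)$ gives
\[
b=q_a(\bar x_1,\bar x_2)\quad\text{with }\bar x_1,\bar x_2\in l\subset\Omega .
\]
Now Lemma~\ref{parity} for $v$ shows that $v(b)$ is even. This contradicts
$v(b)=1$.
\end{proof}

\section{Definability of a numbering of $K$}

\noindent A) \emph{Arithmetic inside finitely generated fields}
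\smallskip

A relation on $\N$ is \defi{arithmetical} if it is definable in $(\N,+,\cdot)$.
By G\"odel, all recursively enumerable relations are arithmetical. For a finitely
generated field $L$, define $\iota:\N\to L$ by $\iota(n):=n$ if $\chr(L)=0$. If
$\chr(L)=p>0$ and a transcendental $t_0\in L$ is given, set $\iota(n):=t_0^n$.
The next lemma goes back to \textsc{R.~Robinson} [RoR].

\begin{lemma}\label{arith}
The image under $\iota$ of an arithmetical relation is definable in $L$, with
the parameter $t_0$ if $\chr(L)>0$, by a formula which depends only on the
relation and on $\chr(L)$.
\end{lemma}

\begin{proof}
It suffices to define $\iota(\N)$ and the images of addition and multiplication.
In characteristic zero use Fact~\ref{input}, 1). In characteristic $p$, the
rings $\F_p[t_0]$ and $\F_p[t_0^{-1}]$ are definable by Fact~\ref{input}, 2).
The powers of $t_0$ are the $x\in1+(t_0-1)\F_p[t_0]$ with
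$x^{-1}\in\F_p[t_0^{-1}]$. Further, $\iota(m+n)=\iota(m)\iota(n)$, and $m$ divides
$n$ if and only if $t_0^m-1$ divides $t_0^n-1$ in $\F_p[t_0]$. Addition and
divisibility define multiplication, because $n^2+n=\operatorname{lcm}(n,n+1)$ and
$(m+n)^2=m^2+2mn+n^2$.
\end{proof}

\noindent B) \emph{Numbering the elements of $K$}

\begin{notations}\label{numbering}
We keep Notations/Remarks~\ref{setup}. In this subsection, definable means
definable in $K$ with parameters.
\begin{itemize}
\item[1)] Write $K=k_d(u)$ and $r:=[K:k_d]$. One can compute effectively in
$k_d$, hence in $K$ using the basis $1,u,\dots,u^{r-1}$. So there is a bijection
$\nu:\N\to K$ such that the operations $\oplus,\otimes$ on $\N$ corresponding to
$+,\cdot$ on $K$ are computable. We fix such a $\nu$.
\item[2)] In formulas, $j,m,n$ range over $\N$, represented in $K$ by $\iota$.
\emph{Square brackets} around a statement indicate an arithmetical condition on
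these variables; it is expressible in $K$ by Lemma~\ref{arith}. For example, if
$\psi$ is any formula with parameters in $K$, then
$\big[\psi(\nu(n_1),\dots,\nu(n_s))\big]$ is arithmetical, because
$\nu:(\N,\oplus,\otimes)\to K$ is an isomorphism.
\item[3)] A subset $S\subset K$ is called \defi{numbered} if the relation
\[
\Gamma_S(n,z):\quad z\in S\ \text{ and }\ z=\nu(n)
\]
is definable. For tuples, $\Gamma_S(\bm m,\bm x)$ and $\nu(\bm m)$ are meant
coordinatewise.
\item[4)] If $S$ is numbered and $g\in K(X_1,\dots,X_s)$, then the set $g(S^s)$ of
values of $g$ on $S^s$, where defined, is numbered. Indeed,
$\Gamma_{g(S^s)}(n,z)$ is equivalent to
\[
\exists\,\bm m,\bm x:\ \ \Gamma_S(\bm m,\bm x)\ \wedge\ z=g(\bm x)\ \wedge\
\big[\nu(n)=g(\nu(\bm m))\big].
\]
\end{itemize}
\end{notations}

\begin{theorem}\label{precise}
The set $K$ is numbered, that is, the map $\iota(n)\mapsto\nu(n)$ is definable.
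\end{theorem}

This implies Theorem~\ref{biint}. The maps $\nu$ and $\iota$ interpret $K$ and
$\N$ in each other. One composite is definable in $K$ by Theorem~\ref{precise},
and the other, $\nu^{-1}\circ\iota:\N\to\N$, is computable.

\begin{proof}[Proof of Theorem~\ref{precise}]
Set $g:=(X_1-X_2)/X_3$.

\smallskip
\underline{Step 1}. \emph{$k_0$ is numbered.} In characteristic zero,
$\Gamma_\N(n,z)$ says that $z=\iota(m)$ for some $m$ with
$\big[\nu(n)=m\cdot1\big]$. So $\N$ is numbered, and so is $\Q=g(\N^3)$.

In characteristic $p$, let $R:=\F_p[t_0]$, and let $\coef_j(z)$ be the
coefficient of $t_0^j$ in $z\in R$. For each $c\in\F_p$, the condition
$\coef_j(z)=c$ on $(j,z)$ is definable, since it is equivalent to
\[
z/\iota(j)-c\ \in\ t_0\,\F_p[t_0]+t_0^{-1}\,\F_p[t_0^{-1}].
\]
Now $\Gamma_R(n,z)$ is equivalent to
\[
z\in R\ \wedge\ \forall j\ \bigvee_{c\in\F_p}\Big(\coef_j(z)=c\ \wedge\
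\big[\nu(n)\in R\text{ and }\coef_j(\nu(n))=c\big]\Big),
\]
where the bracketed condition is recursively enumerable. So $R$ is numbered, and
so is $k_0=g(R^3)$.

\smallskip
\underline{Step 2}. \emph{If $k_{i-1}$ is numbered, then so is $k_i$.} The
condition $\nu(n)\in S_i$ is recursively enumerable, as one can list the monic
polynomials over $k_{i-1}$ and evaluate them at $t_i$. By Key Lemma~\ref{key}
with $y=\nu(n)$, the relation $\Gamma_{S_i}(n,z)$ is equivalent to
\[
\big[\nu(n)\in S_i\big]\ \wedge\ \forall\,\bm m,\bm c:\
\Big(\Gamma_{k_{i-1}}(\bm m,\bm c)\wedge
\big[\varphi(\nu(n);t_i,\nu(\bm m))\big]\Big)\rightarrow\varphi(z;t_i,\bm c).
\]
So $S_i$ is numbered. Every element of $k_i$ is a polynomial in $t_i$ over
$k_{i-1}$ divided by an element of $S_i$, and every such polynomial is a
difference of two elements of $S_i$. Hence $k_i=g(S_i^3)$ is numbered.

\smallskip
\underline{Step 3}. By induction $k_d$ is numbered. Hence so is $K$, which is the
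set of values of $X_1+X_2u+\dots+X_ru^{r-1}$ on $k_d^{\,r}$.
\end{proof}

\section{Proof of the Main Theorem}

If $K$ is finite, let $\vartheta_K$ say that there are exactly $|K|$ elements.
Now let $K$ be infinite. By Theorem~\ref{precise} there is a formula
$\gamma(x,z;\bm y)$ which, for a suitable value of $\bm y=(y_0,\dots,y_s)$ in
$K$, defines the graph of $\iota(n)\mapsto\nu(n)$. In positive characteristic we
arrange that the value of $y_0$ is $t_0$.

\begin{recipe}
Let $\vartheta_K$ say that the characteristic is $\chr(K)$, and that there exists
$\bm y$ with the following properties:
\begin{itemize}
\item[a)] If $\chr(K)>0$, then $y_0$ is transcendental over the prime field. In
this case $\iota$ is formed with $y_0$ in the role of $t_0$.
\item[b)] $\gamma(x,z;\bm y)$ is the graph of a bijection $\lambda$ from
$\iota(\N)$ onto the field.
\item[c)] For all $m,n$ one has
\[
\lambda\iota(m\oplus n)=\lambda\iota(m)+\lambda\iota(n),\qquad
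\lambda\iota(m\otimes n)=\lambda\iota(m)\cdot\lambda\iota(n).
\]
\end{itemize}
\end{recipe}

By Fact~\ref{input} and Lemma~\ref{arith}, this can be written as one sentence
which has the stated meaning in every finitely generated field. It holds in $K$,
with $\lambda\iota=\nu$, and hence in every field isomorphic to $K$. Conversely,
suppose that it holds in a finitely generated field $L$. Then
$\lambda\circ\iota\circ\nu^{-1}:K\to L$ is a bijection preserving addition and
multiplication, so $L\cong K$. \qed

\end{document}
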